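# The Dimension of Latent Class Models via Cell Decompositions, with an Application to Generic Tensor Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by the question of when counting parameters gives the correct degrees of freedom, we study latent class models for $n_1\times\dots\times n_p$ contingency tables or, equivalently, secant varieties of Segre varieties. Abo, Ottaviani and Peterson conjectured that the count is correct outside a short list of exceptions. We prove that it is correct for every number of classes whenever $N\ge 40D^3$, where $N=\prod_i n_i$ and $D=1+\sum_i(n_i-1)$. The proof splits the table into cells, in a way that resembles the decomposition of a Bayes Hilbert space into conditional densities and a discrete summary. Perturbing only the summary allows us to share the parameters among the cells exactly. It follows that the generic rank of $q\times\dots\times q$ tensors of order $p\ge3$ is $\lceil q^p/(p(q-1)+1)\rceil$ for all but finitely many pairs $(q,p)$, and for every $q$ if $p\ge14$. A related division into cells proves the conjecture of Cueto, Morton and Sturmfels on tropical restricted Boltzmann machines for all sufficiently large numbers of visible units.

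## 1 Introduction

In his study of latent structure models, Goodman (1974) observed that three latent classes for four binary items yield a model of dimension 13, although there are 14 parameters. Such a *defect* changes the degrees of freedom of goodness-of-fit tests and rules out identifiability. It is therefore important to know when it occurs.

For a table with $N$ entries, a class together with its unnormalized weight has $D$ parameters. The unnormalized mixtures of $s$ classes are thus expected to have dimension $\min\{sD,N\}$. These mixtures are tensors of rank at most $s$, so the same question determines the rank of a generic tensor. Abo, Ottaviani and Peterson (2009) conjectured that, for $p\ge3$ items, defects occur only for the formats $(3,4,4)$, $(3,2j+1,2j+1)$ and $(2,2,j,j)$, and for unbalanced formats, in which one item has very many categories.

Complete answers are known for several families. Strassen (1983) treated certain three-way formats, Lickteig (1985) all formats $q\times q\times q$, and Catalisano et al. (2011) all binary tables. Ballico (2024) studied the addition of binary factors. Many small formats have been checked by computer (e.g., Chiantini et al., 2014).

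The general results leave a window around the critical value $s=N/D$. For $p$ items with $q$ categories each, Abo et al. (2009, Theorem 5.2) determine the dimension except between two consecutive multiples of $q$. Gesmundo (2013) gives asymptotic bounds for unequal formats. To our knowledge, the best bound for arbitrary formats is due to Blomenhofer and Casarotti (2023), who settle $s\le N/D-D$ and $s\ge N/D+D$. The generic rank lies in the remaining window. The obstacle there is arithmetic: inductive proofs divide the table into parts, and the parameters do not divide evenly among them.

We address this with a degeneration that resembles a construction from density regression. Maier et al. (2021) show that conditioning on a subset is an orthogonal projection in a Bayes Hilbert space. The complementary component is a discrete summary in which that subset is collapsed to a point. They use this to fit the two components separately and to interpret effects through odds ratios. We change the odds ratios between the parts of a table while leaving all conditional distributions within the parts intact. In the limit, this moves parameters from one part to another. Our degeneration is related to the tropical method of Draisma (2008), but keeps generic parameters inside each part.

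Our contributions are as follows. I. We close the window for all formats with $N\ge40D^3$ (Theorem 2.1). II. We obtain the generic rank of these formats and, except for one value of $s$, decide generic identifiability. III. We determine the dimension of all products of latent class models on these formats. IV. We prove the tropical dimension conjecture of Cueto et al. (2010) for large numbers of visible units (Theorem 4.4).

Section 2 introduces the model and the main result. Section 3 develops the decomposition, Section 4 presents applications, and Section 5 discusses what remains open. All proofs are given in the appendix.

## 2 Latent class models

### 2.1 The Bayes Hilbert space

Let $\mathcal T=\{1,\dots,n_1\}\times\dots\times\{1,\dots,n_p\}$ with $2\le n_1\le\dots\le n_p$. The Bayes Hilbert space $B^2(\mathcal T)$ consists of the positive functions on $\mathcal T$ up to scale (Egozcue et al., 2006; van den Boogaart et al., 2014). Its operations are perturbation $f\oplus g=fg$ and powering $\lambda\odot f=f^\lambda$.

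Given a partition of $\mathcal T$ into cells, $B^2(\mathcal T)$ is the orthogonal sum of the Bayes spaces of the cells and the *summary space* of densities that are constant on each cell (cf. Maier et al., 2021, Propositions 3.2 and B.1). We use two elementary properties of perturbation by a summary density $\omega$. It changes no conditional density within a cell. On unnormalized tables it is the invertible linear map $f\mapsto f\omega$, so it preserves the dimension of every sum of subspaces.

### 2.2 Model and main result

Put
$$N=\prod_{i=1}^p n_i,\qquad D=1+\sum_{i=1}^p(n_i-1),$$
and identify $\mathbb R^{\mathcal T}$ with $\mathbb R^{n_1}\otimes\dots\otimes\mathbb R^{n_p}$. The latent class model $\mathcal M_s$ consists of the probability tables that are sums of $s$ positive product tensors. The tangent space to the product tensors at $u=u_1\otimes\dots\otimes u_p\neq0$ is
$$T(u)=\sum_{i=1}^p u_1\otimes\dots\otimes\mathbb R^{n_i}\otimes\dots\otimes u_p ,$$
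which has dimension $D$.

Let $r(s)$ be the maximal dimension of $T(u^1)+\dots+T(u^s)$. This is the maximal Jacobian rank of the polynomial parameterization, and it is attained outside a proper algebraic set of parameters. Hence $\dim\mathcal M_s=r(s)-1$. This is also the dimension of the $s$th secant variety of the complex Segre variety (Terracini's lemma).

**Theorem 2.1.** *If $N\ge40D^3$, then $r(s)=\min\{sD,N\}$ for all $s\ge1$.*

The upper bound is immediate. For the lower bound it suffices to treat $s=\lfloor N/D\rfloor$ and $s=\lceil N/D\rceil$, since subfamilies of a direct sum are direct and supersets of a spanning family span.

## 3 Divide and conquer: sharing parameters among cells

Throughout this section, assume $N\ge40D^3$. Write $a=n_1$, $b=n_2$ and
$$W=\mathbb R^{n_3}\otimes\dots\otimes\mathbb R^{n_p},\qquad M=\dim W,\qquad R=\sum_{i\ge3}(n_i-1).$$
Thus $N=abM$ and $D=a+b+R-1$.

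Choose coprime integers $b_0,b_1\ge b/6$ with $b_0+b_1=b$. One may take $(b\pm1)/2$ for odd $b$, the pair $1,1$ for $b=2$, the pair $b/2\pm1$ if $4\mid b$, and $b/2\pm2$ otherwise. Dividing the categories of the second item accordingly gives $\mathbb R^b=V_0\oplus V_1$.

The table now splits into $2a$ *cells* $(t,\sigma)$, with $1\le t\le a$ and $\sigma\in\{0,1\}$. Cell $(t,\sigma)$ carries the space $e_t\otimes V_\sigma\otimes W$, whose dimension $b_\sigma M$ we call its *capacity*.

### 3.1 Perturbing the odds ratios between cells

Let $\omega$ be the summary density equal to $\exp(2t\sigma)$ on cell $(t,\sigma)$. With $\varepsilon=e^{-\lambda}$, perturbation by $\lambda\odot\omega$ is the linear map $\Phi_\varepsilon$ that multiplies this cell by $\varepsilon^{-2t\sigma}$. It matters that the odds ratios of $\omega$ differ from one. Otherwise $\Phi_\varepsilon$ would merely map product tensors to product tensors.

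For nonzero $v_\sigma\in V_\sigma$ and a nonzero product tensor $w\in W$, define three kinds of subspaces of $V_\sigma\otimes W$:

- the *point* $\mathbb R\,v_\sigma\otimes w$, of dimension $1$;
- the *bar* $V_\sigma\otimes w$, of dimension $b_\sigma$;
- the *tangent* $V_\sigma\otimes w+v_\sigma\otimes T(w)$, of dimension $R+b_\sigma$.

Given $(v_0,v_1,w)$, a class places one tangent, one bar and $a-1$ points in distinct cells according to a row of Table 3.1. The cell containing the tangent is its *home*. The dimensions add up to $D$.

| Type | Home | Bar | Points |
|---|---|---|---|
| plain | $(t,\sigma)$ | $(t,1-\sigma)$ | $(\tau,\sigma)$ for $\tau\ne t$ |
| transfer at $t$ | $(t,0)$ | $(t+1,1)$ | $(\tau,0)$ for $\tau\ne t$ |
| transfer at $t$ | $(t+1,1)$ | $(t,0)$ | $(\tau,1)$ for $\tau\ne t+1$ |
| switch at $t$ | $(t,0)$ | $(t,1)$ | $(\tau,0)$ for $\tau<t$; $(\tau,1)$ for $\tau>t$ |
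| switch at $t$ | $(t+1,1)$ | $(t+1,0)$ | $(\tau,0)$ for $\tau\le t$; $(\tau,1)$ for $\tau>t+1$ |

*Table 3.1: Types of classes. Transfers and switches require $1\le t<a$.*

**Proposition 3.1.** *For each row of Table 3.1 and each $(v_0,v_1,w)$, there are product tensors $u_\varepsilon$ such that every vector in the sum of the listed subspaces is a limit of vectors in $\Phi_\varepsilon T(u_\varepsilon)$ as $\varepsilon\downarrow0$.*

Plain classes are those underlying the splitting method of Abo et al. (2009). The other types use the perturbation. The same $\Phi_\varepsilon$ serves all types, so they can be combined freely.

### 3.2 Dimension within a cell

Call a point, bar or tangent *random* if $v_\sigma$ and the factors of $w$ are independent standard normal vectors. The *load* of a cell is the sum of the dimensions of the subspaces placed in it.

**Proposition 3.2.** *Let $m=R+b_\sigma$. Place $\alpha$ tangents, $\gamma$ bars and any number of points in $V_\sigma\otimes W$, all random and independent. If*
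$$(\alpha+m)m+(\gamma+m)b_\sigma<b_\sigma M,\tag{3.1}$$
*then their span almost surely has dimension equal to the minimum of load and capacity.*

The proof adapts the stationarity argument of Ådlandsvik (1987) and Blomenhofer and Casarotti (2023) to two families of subspaces. That argument needs a margin of order $D^2$. Here the margin costs nothing, because points fill it one dimension at a time.

### 3.3 Exact allocation

**Proposition 3.3.** *Let $s\in\{\lfloor N/D\rfloor,\lceil N/D\rceil\}$. One can choose $s$ classes from Table 3.1 such that*

*(a) every cell has load equal to its capacity, except that the load of $(a,1)$ is its capacity plus $sD-N$;*

*(b) every cell receives at least $2D^2$ points.*

Transfers make the total load correct for each category $t$ of the first item. Switches then make its division between $(t,0)$ and $(t,1)$ correct. Theorem 2.1 follows from these three propositions (Appendix A).

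## 4 Applications

### 4.1 Generic rank and identifiability

**Corollary 4.1.** *If $N\ge40D^3$, a generic complex tensor of format $n_1\times\dots\times n_p$ has rank $\lceil N/D\rceil$. Moreover:*

*(a) For every $\rho\ge1$, the hypothesis holds for all but finitely many formats with $p\ge4$ and $n_p\le\rho n_1$.*

*(b) The generic rank of format $q\times\dots\times q$ is $\lceil q^p/(p(q-1)+1)\rceil$ for all but finitely many $(q,p)$ with $q\ge2$ and $p\ge3$. This holds for every $q\geq2$ if $p\ge14$.*

For example, 14 ternary items give $N=4\,782\,969$ and $D=29$. The theorem of Abo et al. leaves the generic rank undecided between $164\,930$ and $164\,931$. It is $164\,930$, for which the parameter count exceeds $N$ by exactly one.

**Corollary 4.2.** *Let $N\ge40D^3$. For almost all parameters, $\mathcal M_s$ is identifiable up to relabeling if $s\le\lfloor N/D\rfloor-1$, and it is not identifiable if $s>N/D$.*

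### 4.2 Additive models with latent class components

Sums $f_1\oplus\dots\oplus f_J$ with $f_j\in\mathcal M_{s_j}$ form an additive model in $B^2(\mathcal T)$, known as the discrete restricted Boltzmann machine (Montúfar and Morton, 2015). Montúfar and Morton (2017) determined its dimension for binary units by a reduction to mixtures. Their reduction now applies to all formats covered by Theorem 2.1.

**Corollary 4.3.** *If $N\ge40D^3$, this model has dimension $\min\{sD,N\}-1$, where $s=1+\sum_j(s_j-1)$.*

Let $\mathcal A$ be the space of functions $x\mapsto\sum_i a_i(x_i)$ on $\mathcal T$. For $\mathcal T=\{0,1\}^n$ and $k$ binary hidden units, scaling all parameters by $\lambda$, powering by $1/\lambda$ and letting $\lambda\to\infty$ yields the log-densities
$$a_0+\sum_{j=1}^k\max\{0,a_j\},\qquad a_0,\dots,a_k\in\mathcal A .$$
Taken modulo constants, they form the *tropical restricted Boltzmann machine*.

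Cueto et al. (2010) conjectured that this model also has the expected dimension. They proved this for values of $k$ outside a range determined by packing and covering codes. The tropical statement does not follow from the ordinary one and remained open (Montúfar, 2018). Dividing the cube into cells and balancing their loads exactly gives the following.

**Theorem 4.4.** *There is an $n_0$ such that, for all $n\ge n_0$ and all $k\ge0$, the tropical restricted Boltzmann machine has dimension $\min\{nk+n+k,\,2^n-1\}$.*

## 5 Conclusion

We showed that latent class models have no defect once the table has at least $40D^3$ entries. Separating conditional densities from their summary lets us move parameters between cells while keeping them generic within each cell.

The conjecture of Abo, Ottaviani and Peterson is not proved in full. Our hypothesis excludes three-way tables, some strongly unequal formats, and small formats. Some restriction is necessary because of the known exceptions, but we have not optimized the constant 40. Corollary 4.2 leaves the value $s=\lfloor N/D\rfloor$ undecided. The threshold $n_0$ in Theorem 4.4 is effective but large, and we do not settle the tropical conjecture below it.

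# APPENDIX

## A Proofs for Sections 2 and 3

We first record some consequences of $N\ge40D^3$. Since $n_i\le D$, we have $p\ge4$. Since $n_i\le2^{n_i-1}$, we have $40D^3\le2^{D-1}$, so $D\ge20$. The ordering of the $n_i$ gives $4(a-1)\le D-1$, $3(b-1)\le D-2$ and $R\ge a+b-2=D-R-1$. Therefore
$$a\le0.29D,\qquad b\le0.35D,\qquad R-1\ge0.42D.\tag{A.1}$$

*Proof of Proposition 3.1.* For $u=x\otimes v\otimes w$,
$$T(u)=\mathbb R^a\otimes v\otimes w+x\otimes\mathbb R^b\otimes w+x\otimes v\otimes T(w).\tag{A.2}$$
Vectors in $\Phi_\varepsilon T(u)$ may be rescaled before taking limits.

For a plain class take $x=e_t$ and $v=v_\sigma$. Then (A.2) is the sum of the listed subspaces, each of which is invariant under $\Phi_\varepsilon$.

For a transfer at $t$ take $x=e_t+\varepsilon e_{t+1}$ and $v=v_\sigma$, where $\sigma$ is the second index of the home. The first summand of (A.2) is invariant and supplies the points. For $y\in V_0\otimes W$ we have $\Phi_\varepsilon(x\otimes y)\to e_t\otimes y$. For $y\in V_1\otimes W$ we have
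$$\varepsilon^{2t+1}\Phi_\varepsilon(x\otimes y)=(\varepsilon e_t+e_{t+1})\otimes y\to e_{t+1}\otimes y.$$
Applied to the last two summands of (A.2), these limits give the listed tangent and bar.

For a switch at $t$ take $v=v_0+\varepsilon^{2t+1}v_1$, and $x=e_t$ or $x=e_{t+1}$ according to the home. The second summand of (A.2) is invariant. For $w'\in W$,
$$\Phi_\varepsilon(e_\tau\otimes v\otimes w')=e_\tau\otimes(v_0+\varepsilon^{2(t-\tau)+1}v_1)\otimes w'.$$
After rescaling, this tends to $e_\tau\otimes v_0\otimes w'$ if $\tau\le t$ and to $e_\tau\otimes v_1\otimes w'$ if $\tau>t$. This gives the listed subspaces. ∎

*Proof of Proposition 3.2.* Dimensions of sums of the random subspaces are ranks of polynomial matrices, so they are almost surely constant. The same then holds for the intersection of two such sums. Let $U(i,j)$ denote a sum of $i$ tangents and $j$ bars, all independent.

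Suppose that the sum $U(\alpha,\gamma)$ is not direct. Then, for some $i\le\alpha$ and $j\le\gamma$, a further independent tangent or bar $L$ meets $U(i,j)$ nontrivially. The numbers
$$\delta_l=\dim\bigl(L\cap U(i+l,j+l)\bigr),\qquad 0\le l\le m,$$
are nondecreasing and lie in $\{1,\dots,m\}$. Hence $\delta_l=\delta_{l+1}$ for some $l<m$.

Let $U$ and $U'$ be independent copies of $U(i+l,j+l)$. Pass from $U$ to $U'$ by replacing one summand at a time. Any two consecutive sums lie in a common copy of $U(i+l+1,j+l+1)$. Because $\delta_l=\delta_{l+1}$, both have the same intersection with $L$ as this larger sum. Thus $L\cap U=L\cap U'\ne0$ almost surely. By Fubini's theorem, some fixed nonzero vector lies in $U'$ almost surely.

The vectors with this property form a subspace. It is invariant under $GL(V_\sigma)\times\prod_{i\ge3}GL(n_i)$, because this group preserves the null sets of the parameters. The group acts irreducibly on $V_\sigma\otimes W$, so $U'=V_\sigma\otimes W$ almost surely. This contradicts (3.1).

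The tangents and bars therefore form a direct sum. Product tensors span $V_\sigma\otimes W$, so a random point almost surely lies outside any given proper subspace. Each point thus raises the dimension by one until the capacity is reached. ∎

*Proof of Proposition 3.3.* Put $\Delta=sD-N$ and $d=D-a=R+b-1$. Then $|\Delta|<D$ and $s\ge40D^2$. We call the union of the cells $(t,0)$ and $(t,1)$ *slice* $t$.

**Step 1: slice totals.** Define $S_t=\lceil t(bM-s)/d\rceil$ for $0\le t<a$, and $S_a=s$. Let $s_t=S_t-S_{t-1}$. Set
$$\varphi_t=dS_t-t(bM-s)\in[0,d)\quad(0\le t<a),\qquad\varphi_a=0.$$
Direct substitution gives
$$s+ds_t-\varphi_t+\varphi_{t-1}=\begin{cases}bM,&t<a,\\ bM+\Delta,&t=a.\end{cases}\tag{A.3}$$
Since $(bM-s)/d=s/a-\Delta/(ad)$, it follows that
$$|s_t-s/a|\le1+|\Delta|/d\le3.$$

As $b_0$ and $b_1$ are coprime, we can write $\varphi_t=f_tb_1-g_tb_0$ with integers $0\le g_t<b_1$ and $0\le f_t\le2D$. In particular, $f_t=g_t=0$ for $t\in\{0,a\}$.

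We will give $s_t$ classes their home in slice $t$. We will use $f_t$ transfers at $t$ with home $(t,0)$, and $g_t$ transfers at $t$ with home $(t+1,1)$. Without transfers, every class contributes $1$ to every slice and a further $d$ to its home slice. The transfers at $t$ move a net load $\varphi_t$ from slice $t$ to slice $t+1$. Hence the left side of (A.3) is the load of slice $t$.

**Step 2: division within slices.** Let $\alpha_t$ be the number of classes with home $(t,0)$, and let $\pi_t$ be the number with a point or a tangent in $(t,0)$. This cell then contains $s_t-\alpha_t+g_t-g_{t-1}$ bars, so its load is
$$\pi_t+(R+b_0-1)\alpha_t+b_0(s_t-\alpha_t+g_t-g_{t-1}).$$
This equals $b_0M$ exactly when
$$\pi_t+(R-1)\alpha_t=K_t:=b_0(M-s_t-g_t+g_{t-1}).\tag{A.4}$$

Since $R-1\le D$, we can choose integers $\pi_t\equiv K_t\pmod{R-1}$ such that
$$D\le\pi_1-\pi_2<2D,\qquad0\le\pi_t-\pi_{t+1}<D\quad(2\le t<a).$$
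Define $\alpha_t$ by (A.4), and put $A=\sum_t\alpha_t$. Adding $R-1$ to all $\pi_t$ raises $\pi_1-A$ by $R-1+a=D-b$. After a suitable shift, we therefore have $0\le\pi_1-A<D$. Consequently $\pi_2<A$, and $|\pi_t-A|<aD$ for all $t$.

Use the following switches:

- $\pi_1-A$ switches at $1$ with home $(2,1)$;
- $A-\pi_2$ switches at $1$ with home $(1,0)$;
- $\pi_t-\pi_{t+1}$ switches at $t$ with home $(t,0)$, for $2\le t<a$.

All classes other than these switches and the transfers are plain. Without switches, each cell $(t,0)$ would contain a point or a tangent of exactly $A$ classes. By Table 3.1 and telescoping, the switches change this number to $\pi_t$. Thus (A.3) and (A.4) give (a), provided that every home has enough classes to supply its transfers and switches. At most $4D$ are needed per home.

**Step 3: feasibility.** Let $\theta=b_0/b\in[1/6,5/6]$. Since $b_0M=\theta(sD-\Delta)/a$, we have
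$$K_t=\theta s(D-b)/a+E_t,\qquad |E_t|\le D/2+3b+b^2/4\le D^2/8,$$
by (A.1) and $D\ge20$. Summing (A.4) over $t$ gives
$$(D-b)(A-\theta s)=\sum_tE_t-\sum_t(\pi_t-A).$$
By (A.1),
$$|A-\theta s|\le\frac{a}{D-b}\Bigl(\frac{D^2}8+aD\Bigr)\le0.2D^2,\qquad\text{so}\qquad|\pi_t-\theta s|\le D^2/2.$$

Equation (A.4) also gives $(R-1)(\alpha_t-\theta s/a)=E_t-(\pi_t-\theta s)$. Hence $|\alpha_t-\theta s/a|\le1.5D$. The number $\beta_t=s_t-\alpha_t$ of classes with home $(t,1)$ therefore satisfies $|\beta_t-(1-\theta)s/a|\le2D$. In particular,
$$\alpha_t,\ \beta_t\ \ge\ \frac{s}{6a}-2D\ >\ 20D,$$
so the construction is feasible.

Finally, the cells $(t,0)$ and $(t,1)$ contain $\pi_t-\alpha_t$ and $s-\pi_t-\beta_t$ points, respectively. Both numbers are at least
$$\frac s6\Bigl(1-\frac1a\Bigr)-\frac{D^2}2-2D\ \ge\ \frac s{12}-0.6D^2\ \ge\ 2D^2.$$
This proves (b). ∎

*Proof of Theorem 2.1.* Let $s\in\{\lfloor N/D\rfloor,\lceil N/D\rceil\}$. Take the classes from Proposition 3.3, with independent random parameters $(v_0,v_1,w)$. A class places at most one subspace in each cell, so the subspaces within a cell are independent.

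By Proposition 3.3, the tangents and bars in cell $(t,\sigma)$ have total dimension at most $b_\sigma M+D-2D^2$. Since $m(m+b_\sigma)\le1.35D^2$, condition (3.1) holds. Almost surely, the conclusion of Proposition 3.2 then holds in all cells simultaneously. Fix such parameters. The span of all placed subspaces is the direct sum of its parts in the cells and has dimension $\min\{sD,N\}$.

By Proposition 3.1, a basis of this span is a limit of vectors in
$$\Phi_\varepsilon\bigl(T(u^1_\varepsilon)+\dots+T(u^s_\varepsilon)\bigr).$$
Linear independence is an open condition and $\Phi_\varepsilon$ is invertible. Hence $r(s)\ge\min\{sD,N\}$. The reduction in Section 2.2 completes the proof. ∎

## B Proofs of the corollaries

*Proof of Corollary 4.1.* The generic rank is the least $s$ with $r(s)=N$. If $n_p\le\rho n_1$, then $N\ge n_1^p$ and $D\le p\rho n_1$. The hypothesis thus follows from $n_1^{p-3}\ge40\rho^3p^3$. This fails for only finitely many pairs with $n_1\ge2$ and $p\ge4$, which gives (a).

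For $\rho=1$, this inequality holds whenever $n_1\ge3$ and $p\ge14$. For (b), it remains to cite two results. The formula holds for $p=3$ and $q\ne3$ (Lickteig, 1985), and for $q=2$ and $p\ge5$ (Catalisano et al., 2011). ∎

*Proof of Corollary 4.2.* Massarenti and Mella (2024) prove the following. Let $X\subset\mathbb P^{N-1}$ be an irreducible nondegenerate complex variety of dimension $D-1$ with nondegenerate Gauss map. Suppose that $(s+1)D\le N$ and that its $(s+1)$th secant variety has the expected dimension. Then a general point of its $s$th secant variety has a unique decomposition into $s$ points of $X$.

The Segre variety is smooth and nonlinear, so its Gauss map is nondegenerate. Theorem 2.1 supplies the dimension hypothesis. The exceptional parameters lie in a proper algebraic set, whose real points have Lebesgue measure zero. For $s>N/D$, generic fibers of the parameterization have positive dimension. ∎

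*Proof of Corollary 4.3.* Up to constants, the log-densities are
$$a_0+\sum_j\log\Bigl(1+\sum_{l=2}^{s_j}e^{a_{jl}}\Bigr),\qquad a_0,a_{jl}\in\mathcal A.$$
There are $sD$ parameters, which gives the upper bound. The image of the differential is
$$\mathcal A+\sum_{j,l}\frac{e^{a_{jl}}}{1+\sum_{l'}e^{a_{jl'}}}\,\mathcal A .$$
Replace every $a_{jl}$ by $a_{jl}-\lambda$, rescale the summands and let $\lambda\to\infty$. This shows that the maximal rank is at least $\dim(\mathcal A+\sum_{j,l}e^{a_{jl}}\mathcal A)$.

For a positive product tensor $u$ we have $T(u)=u\mathcal A$. Choose positive $u^1,\dots,u^s$ attaining $r(s)$ and divide by $u^1$. The resulting space has the form just displayed and dimension $\min\{sD,N\}$. Passing to the quotient by constants subtracts one. ∎

## C Proof of Theorem 4.4

Notation in this appendix is local. We have $D=n+1$, the space $\mathcal A$ consists of the affine functions on the cube, and $n$ is assumed large throughout.

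On an open set of parameters where the sets $H_j=\{a_j>0\}$ are fixed, the parameterization is linear with image
$$\mathcal L=\mathcal A+\sum_{j=1}^k\mathbb 1_{H_j}\mathcal A.$$
It suffices to find half-spaces with $\dim\mathcal L=\min\{(k+1)D,2^n\}$ for $k+1\in\{\lfloor2^n/D\rfloor,\lceil2^n/D\rceil\}$.

Choose $c$ with $D/64<2^c\le D/32$. Write points of the cube as $(z,y)$, with $z\in Z=\{0,1\}^c$ and $y\in Y=\{0,1\}^e$, where $e=n-c$. The cells are the sets $Z\times\{y\}$. Let $Z_0=\{z:|z|\le1\}$, where $|z|$ is the number of ones.

Further write $Y=P\times Q$, where $P$ is a cube of dimension $r=\lceil4\log_2n\rceil$ and $Q$ has dimension $f=e-r$. The sets $P\times\{u\}$ are called *blocks*.

**Step 1: seats.** We choose $k$ disjoint vertices and edges of $Y$, called *seats*. Of these, $4f|Q|$ will be *bridges* between blocks. Distribute the others so that block $u$ receives $m_u\in\{m,m+1\}$ of them. Then $|P|/70\le m_u\le|P|/32$.

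In each block, greedily choose a disjoint pattern consisting of $J=\lfloor m/(2r)\rfloor$ edges in each direction of $P$ and $m_u-rJ$ vertices. Translate the patterns by independent uniform elements of $P$.

For $y=(\xi,u)$, let $X_0(y)$ count the neighbors $u'$ of $u$ for which $(\xi,u')$ is a vertex seat. For $1\le i\le r$, let $X_i(y)$ count those for which it lies in an edge seat of direction $i$. These are sums of $f$ independent indicators, with means $f(m-rJ)/|P|+O(1)$ and $2fJ/|P|$, respectively.

By Hoeffding's inequality, the probability that some $X_i(y)$ in a given block deviates from its mean by more than $n^{2/3}$ is at most $2(r+1)|P|\exp(-2n^{1/3})$. Each such event is mutually independent of all but $f^2$ of the others. By the Lovász local lemma, we can fix translations for which none of them occurs.

Now place eight bridges $\{(\xi,u),(\xi,u')\}$ over every edge $uu'$ of $Q$. We require them to avoid the patterns and to have mutual distance at least three. This can be done greedily: the patterns forbid at most $|P|/8$ values of $\xi$, and earlier bridges forbid $O(n^3r^2)=o(|P|)$ values.

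**Step 2: anchors and slots.** Designate a vertex $y_F$ in each seat $F$. Among the eight bridges over an edge, let four have $y_F$ in each of the two blocks. The *anchors* of $F$ are the affinely independent points
$$(Z_0\times\{y_F\})\cup(\{0\}\times F).$$
Its *slots* are the translates $G$ of $F$ obtained by flipping one coordinate of $Y$ that is constant on $F$. Slots are counted with multiplicity. Each seat has exactly $D$ anchors and slots in total.

More than half of $Y$ is covered by no seat, and a hyperplane contains at most half of a cube. We can therefore choose uncovered, affinely independent points $y_0,\dots,y_e$. We add the $D$ affinely independent *global anchors*
$$(Z_0\times\{y_0\})\cup(\{0\}\times\{y_1,\dots,y_e\}).$$

Let $\alpha(y)$ count the anchors in cell $y$. Define the load $\ell(y)$ as $\alpha(y)$, plus the number of vertex slots at $y$, plus half the number of edge slots containing $y$. Its mean over $Y$ is $\mu=(k+1)D/|Y|$. The construction has the following properties.

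1. Every vertex occurs as a slot at least $c+1$ times. Every edge within a block occurs as a slot at least $\kappa$ times, where $\kappa=\Omega(n/\log n)$. Both claims follow from the bounds on the $X_i$.
2. Every vertex lies in at most one slot of a bridge, by the spacing of the bridges. Over each edge of $Q$ lie exactly $8(e-1)$ such slots.
3. We have $\ell(y)=X_0(y)+\frac12\sum_{i\ge1}X_i(y)+O(\log n)$. Hence $\beta:=\max_y|\ell(y)-\mu|=O(n^{2/3}\log n)$.
4. The total load of each block is within $2D$ of $\mu|P|$. Indeed, the patterns contribute $(D-f)m_u+\sum_{u'\sim u}m_{u'}\in[Dm,D(m+1)]$, the bridges contribute equally to all blocks, and the global anchors contribute at most $D$.

**Step 3: exact allocation.** For $S\subset Y$, let $\operatorname{cut}(S)$ count the edge slots with exactly one end in $S$. Let $U\subset Q$ index the blocks more than half of which lie in $S$. Put
$$\nu=|S\mathbin\triangle(P\times U)|,\qquad h=\min\{|U|,|Q\setminus U|\}.$$

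The edge boundary of a subset of a cube is at least the smaller of the sizes of the subset and its complement. Apply this in each block and in $Q$. By properties 1 and 2,
$$\operatorname{cut}(S)\ge\kappa\nu+8(e-1)h-\nu.$$
By properties 3 and 4, and since $\ell-\mu$ sums to zero,
$$\Bigl|\sum_{y\in S}(\ell(y)-\mu)\Bigr|\le\beta\nu+2Dh\le\tfrac12\operatorname{cut}(S).\tag{C.1}$$

The number of slots contained in $S$ is $\sum_S(\ell-\alpha)-\frac12\operatorname{cut}(S)$. The number meeting $S$ is $\sum_S(\ell-\alpha)+\frac12\operatorname{cut}(S)$. By (C.1) and Hall's marriage theorem, we can assign every slot to one of its vertices so that each $y$ receives

- at most $2^c-\alpha(y)$ slots, if $\mu\le2^c$;
- at least $2^c-\alpha(y)$ slots, if $\mu>2^c$.

Let each slot $G$ pick a non-anchor point $x_G$ in its assigned cell. By property 1, vertex slots can pick all non-anchor points with $z\in Z_0$. All remaining picks are made with $|z|\ge2$. We can make the picks distinct in the first case and exh
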